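\documentclass[10pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\ex}{\mathbf{e}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title[Non-local minimal surfaces with measurable kernels]{Partial regularity\\ for non-local minimal surfaces\\ with measurable kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the minimizers of non-local perimeters of the form
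\[
\frac12\iint_{\R^{2n}\setminus(\R^n\setminus\Omega)^2}|\one_E(x)-\one_E(y)|\,K(x-y)\,dx\,dy,
\]
where the even kernel $K$ is only measurable and comparable to $|z|^{-n-s}$, with $s\in(0,1)$. We prove that their boundaries are $C^{1,\alpha}$ outside a closed set of dimension strictly less than $n-2-s$, which is empty in the plane. This is a non-local counterpart of the theorem of Almgren, Schoen and Simon on elliptic parametric integrals.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Problem setting}
Let $n\ge2$ and $s\in(0,1)$. The $K$-perimeter of a measurable set $E\subset\R^n$ in a bounded open set $\Omega$ is
\[
P_K(E,\Omega):=\frac12\iint_{\R^{2n}\setminus(\R^n\setminus\Omega)^2}|\one_E(x)-\one_E(y)|\,K(x-y)\,dx\,dy.
\]
Our only assumptions on the kernel are that it is measurable and that, for a.e.~$z\in\R^n$,
\begin{equation}\label{K1}\tag{K1}
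K(z)=K(-z)
\end{equation}
and
\begin{equation}\label{K2}\tag{K2}
\frac{\lambda}{|z|^{n+s}}\le K(z)\le\frac{\Lambda}{|z|^{n+s}},
\end{equation}
with $0<\lambda\le\Lambda$. Thus $K$ need not be radial, homogeneous or continuous. Some examples are listed in Appendix~\ref{app}.

For $K(z)=|z|^{-n-s}$, the regularity theory of minimizers was founded by Caffarelli, Roquejoffre and Savin~\cite{CRS}, and extended to almost minimizers in~\cite{CG}. It rests on an improvement of flatness, and on a monotonicity formula which reduces the study of singularities to that of cones. Savin and Valdinoci~\cite{SV} showed that planar minimizing cones are flat, so that the singular set has dimension at most $n-3$. Recent advances for this kernel include the flatness of stable cones in $\R^3$, see~\cite{Cones}, and an improvement of flatness for stationary sets, see~\cite{Flat}.

Much less is known for other kernels, such as the anisotropic ones of~\cite{Lud}, because no monotonicity formula is available. The closest earlier work is that of Cinti, Serra and Valdinoci~\cite{CSV}. Under bounds on the first two derivatives of $K$, they proved that stable sets have locally finite classical perimeter and, in the plane, are quantitatively flat. An improvement of flatness for phase transitions with smooth homogeneous anisotropic kernels is due to Dipierro, Serra and Valdinoci~\cite{DSV}. To our knowledge, no bound below $n-1$ on the dimension of the singular set was known for general smooth anisotropic kernels. For measurable kernels we know of no result on the differentiability of minimizers, even in the plane.

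Anisotropic local perimeters also lack a monotonicity formula. In that case Almgren, Schoen and Simon~\cite{SSA} used the second variation to show that the singular set of a minimizing boundary in $\R^n$ is $\mathcal H^{n-3}$-negligible. We prove a non-local theorem of this kind under \eqref{K1} and \eqref{K2} alone.

\subsection{Regularity of minimizers}
We use the following notion, which allows for a bounded prescribed curvature.

\begin{defn}
Let $\omega\ge0$. A set $E$ is an {\rm $\omega$-minimizer} in $\Omega$ if $P_K(E,\Omega)<+\infty$ and
\[
P_K(E,\Omega)\le P_K(F,\Omega)+\omega|E\triangle F|\qquad\text{whenever }E\triangle F\subset\Omega.
\]
When $\omega=0$ we call $E$ a {\rm minimizer}.
\end{defn}

We write $\partial E$ for the set of points all of whose neighborhoods meet both $E$ and its complement in positive measure. The flatness of $E$ in $B_r(x)$ is
\[
\ex(E;x,r):=r^{-n}\inf_H\big|(E\triangle H)\cap B_r(x)\big|,
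\]
where $H$ ranges over all half-spaces. A constant is called \emph{universal} if it depends only on $n$, $s$, $\lambda$ and $\Lambda$.

\begin{theorem}\label{main}
Let \eqref{K1} and \eqref{K2} hold, and let $E$ be an $\omega$-minimizer in $\Omega$. There are universal $\alpha,\delta>0$ and a relatively closed set $\Sigma\subset\partial E\cap\Omega$ such that $(\partial E\cap\Omega)\setminus\Sigma$ is a hypersurface of class $C^{1,\alpha}$.

If $n=2$, then $\Sigma$ is empty. If $n\ge3$, every compact subset of $\Sigma$ has upper Minkowski dimension at most
\[
n-2-s-\delta.
\]
In particular, $\mathcal H^{n-2-s}(\Sigma)=0$.
\end{theorem}

Regular points are detected by a flatness criterion.

\begin{theorem}\label{epsreg}
Let \eqref{K1} and \eqref{K2} hold. There are universal $\epsilon_*,r_*,\alpha>0$ with the following property. If $E$ is an $\omega$-minimizer in $B_r(x_0)$, with $x_0\in\partial E$, $\omega r^s\le1$ and $\ex(E;x_0,r)\le\epsilon_*$, then $\partial E\cap B_{r_*r}(x_0)$ is a graph of class $C^{1,\alpha}$.
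\end{theorem}

Since all constants are scale invariant, we also obtain a rigidity statement.

\begin{corol}\label{bern}
Let \eqref{K1} and \eqref{K2} hold, let $E$ be a minimizer in every ball, and let $x_0\in\partial E$. If $n=2$, or if $\liminf_{R\to+\infty}\ex(E;x_0,R)<\epsilon_*$, then $E$ is a half-space.
\end{corol}

\begin{rem}{\rm
As $s\nearrow1$, the exponent $n-2-s$ tends to the exponent $n-3$ of~\cite{SSA}. We do not know the optimal dimension for kernels satisfying \eqref{K1} and \eqref{K2}. For $K(z)=|z|^{-n-s}$, the results quoted above are stronger than Theorem~\ref{main}.}
\end{rem}

The proof has two parts. The first exploits an inequality for the derivatives $\psi$ of a stable configuration, whose left-hand side is \emph{linear} in the negative part $\psi_-$, while the main term on the right is \emph{quadratic} in $\psi_-$. This forces $\psi_-$ to vanish as soon as it is small, which gives regularity of flat sets. The same inequality bounds a non-local curvature, and hence the size of the singular set.

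The second part deals with the roughness of $K$. Distant interactions act on $E$ as a force that is merely bounded, so the equation cannot be differentiated. We freeze these interactions, smooth the resulting force, and solve a penalized Allen--Cahn problem. This produces a set that is close to $E$ and satisfies the inequality. Its perimeter bound improves our knowledge of $E$, and thereby of the force, and the procedure can be iterated.

Several ingredients are borrowed. Testing stability with truncated derivatives goes back to Sternberg and Zumbrun~\cite{SZ}. Non-local versions, and the perimeter bounds that follow from them for smooth kernels, are in~\cite{SV,CSV,CCS}. The principle that an almost monotone solution of a non-local problem is monotone is familiar from obstacle problems, see~\cite{CROS}. The decay of oscillation follows the scheme of~\cite{Sil06}, the absorption in Lemma~\ref{bv} is in the spirit of~\cite{Sim}, and the penalization by a signed distance comes from~\cite{ATW}.

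\subsection{Organization of the paper}
Section~\ref{sec2} collects the consequences of the density estimates. In Section~\ref{sec3} we introduce a class of stable functions, and Section~\ref{sec4} proves that flat sets in this class are regular. Section~\ref{sec5} constructs comparison sets in the class, and Section~\ref{sec6} shows that they approximate $\omega$-minimizers at an algebraic rate. The main results are proved in Section~\ref{sec7}.

\section{Preliminaries}\label{sec2}

\subsection{Notation and scaling}
We write $k(x,y):=|x-y|^{-n-s}$. The letters $c$ and $C$ denote positive universal constants, and $a\lesssim b$ means $a\le Cb$. We use the basic theory of sets of finite perimeter as in~\cite{Mag}.

If $E$ is an $\omega$-minimizer in $\Omega$, then $E/r$ is an $\omega r^s$-minimizer in $\Omega/r$ for the kernel $r^{n+s}K(r\,\cdot)$. This kernel satisfies \eqref{K1} and \eqref{K2} with the same constants, so we may rescale freely.

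\subsection{Density estimates}
Set $T_\tau:=\{x:\dist(x,\partial E)\le\tau\}$.

\begin{lemma}\label{dens}
Let $E$ be a $1$-minimizer in $B_{4r}(x)$, with $r\le1$. If $x\in\partial E$, then
\begin{equation}\label{d1}
\min\big\{|E\cap B_r(x)|,\,|B_r(x)\setminus E|\big\}\ge cr^n.
\end{equation}
Moreover, for any $x$ and any $\tau\in(0,r]$,
\begin{equation}\label{d2}
|T_\tau\cap B_r(x)|\lesssim\tau^sr^{n-s}.
\end{equation}
\end{lemma}

\begin{proof}
Let $A_t:=E\cap B_t(x)$. Comparing $E$ with $E\setminus A_t$, and using \eqref{K2} and the fractional isoperimetric inequality, we get
\[
|A_t|^{1-s/n}\lesssim\int_{A_t}(t-|y-x|)^{-s}\,dy+|A_t|.
\]
The last term is bounded by the integral, since $t\le1$. The iteration in the proof of \cite[Theorem~4.1]{CRS} uses only this inequality and gives $|A_r|\ge cr^n$. The same holds for the complement of $E$.

Comparison with $E\cup B_{3r}(x)$ gives $P_K(E,B_{3r}(x))\lesssim r^{n-s}$. Take a maximal $\tau$-separated family $\{z_i\}$ in $\partial E\cap\overline{B}_{r+\tau}(x)$. By \eqref{d1}, each of the disjoint balls $B_{\tau/2}(z_i)$ contributes at least $c\tau^{n-s}$ to this energy. The balls $\overline B_{2\tau}(z_i)$ cover $T_\tau\cap B_r(x)$, and \eqref{d2} follows.
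\end{proof}

In particular $\partial E$ is negligible, and we may take $E$ to be open in $\Omega$. It also follows from \eqref{d1} that if $x\in\partial E$ and $|(E\triangle H)\cap B_r(x)|\le\epsilon r^n$ for a half-space $H$, with $\epsilon$ small, then
\begin{equation}\label{d3}
\dist(y,\partial H)\lesssim\epsilon^{1/n}r\qquad\text{for all }y\in\partial E\cap B_{r/2}(x).
\end{equation}

\begin{lemma}\label{cover}
Let $E$ be a $1$-minimizer in $B_{8r}(x)$, with $r\le1$, and let $\tau\le r/4$. For every $M\ge1$ and every set $F$ of finite perimeter in $B_{2r}(x)$,
\begin{align}
|T_{\tau/M}\cap B_r(x)|&\lesssim M^{-s}\,|T_\tau\cap B_{2r}(x)|,\label{c1}\\
|T_\tau\cap B_r(x)|&\lesssim\tau\,|D\one_F|(B_{2r}(x))+|(E\triangle F)\cap B_{2r}(x)|.\label{c2}
\end{align}
\end{lemma}

\begin{proof}
Let $\{z_i\}$ be as in the previous proof. The number of these points is at most $C\tau^{-n}|T_\tau\cap B_{2r}(x)|$, and \eqref{d2} gives $|T_{\tau/M}\cap B_{2\tau}(z_i)|\lesssim M^{-s}\tau^n$. This proves \eqref{c1}. By \eqref{d1} and the Poincar\'e inequality,
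\[
\tau^n\lesssim\tau\,|D\one_F|(B_{\tau/2}(z_i))+|(E\triangle F)\cap B_{\tau/2}(z_i)|.
\]
Summing over $i$ gives \eqref{c2}.
\end{proof}

\section{A class of stable functions}\label{sec3}

For $u\in BV_{\rm loc}$ and $v\in\R^n$, we denote by $\psi_\pm$ the positive and negative parts of the measure $v\cdot Du$.

\begin{defn}\label{class}
Let $\Gamma\ge1$ and let $U$ be an open ball. A function $u:U\to[0,1]$ belongs to $\Sc_\Gamma(U)$ if the following holds for every ball $D=B_r(x_0)\subset U$. First,
\begin{equation}\label{S1}
|Du|(D)\le\Gamma r^{n-1}.
\end{equation}
Second, for every $v\in\R^n$ and every Lipschitz function $\eta$ compactly supported in $B_{r/2}(x_0)$,
\begin{equation}\label{S2}
\begin{split}
\iint_{D\times D}\eta(x)^2k\,d\psi_-(x)\,d\psi_+(y)
\le{}&\Gamma\iint_{D\times D}(\eta(x)-\eta(y))^2k\,d\psi_-(x)\,d\psi_-(y)\\
&+\Gamma|v|\,r^{-1-s}\int_D\eta^2\,d\psi_-.
\end{split}
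\end{equation}
\end{defn}

This definition is invariant under translations, rotations, dilations and restriction to smaller balls. In this section and the next, constants may depend on $\Gamma$; later $\Gamma$ will be universal. By \eqref{S1}, whenever $B_\rho(x)\subset U$,
\begin{equation}\label{diag}
\int_{B_\rho(x)}|x-y|^{2-n-s}\,d|Du|(y)\lesssim\rho^{1-s}.
\end{equation}

\begin{lemma}\label{closed}
If $u_j\in\Sc_\Gamma(U)$ and $u_j\to u$ in $L^1(U)$, then $u\in\Sc_\Gamma(U)$. Moreover, $(v\cdot Du_j)_\pm$ converges weakly in $U$ to $(v\cdot Du)_\pm$, for every $v$.
\end{lemma}

\begin{proof}
The bound \eqref{S1} passes to the limit. Along a subsequence, $(v\cdot Du_j)_\pm$ converges weakly to some $\sigma_\pm$, with $\sigma_+-\sigma_-=v\cdot Du$. Let $D\Subset U$ satisfy $\sigma_\pm(\partial D)=0$. The left-hand side of \eqref{S2} is lower semicontinuous. The right-hand side converges to a finite limit, because \eqref{diag} controls a neighborhood of the diagonal uniformly in $j$. Hence $\sigma_\pm$ satisfy \eqref{S2} in $D$.

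It follows that $\sigma:=\sigma_+\wedge\sigma_-$ satisfies $\iint_{Q\times Q}k\,d\sigma\,d\sigma<+\infty$ for all sufficiently small cubes $Q\Subset U$. Dividing $Q$ into subcubes of side $\ell$ and using the Cauchy--Schwarz inequality, we see that this integral is at least $c_Q\ell^{-s}\sigma(Q)^2$. Letting $\ell\to0$ gives $\sigma=0$. Therefore $\sigma_\pm=(v\cdot Du)_\pm$, and the whole sequence converges. For a general ball, \eqref{S2} follows by approximating its radius from below.
\end{proof}

When $u=\one_F$, we write $\mu:=|D\one_F|$ and $D\one_F=\nu\mu$, so that $\psi_\pm=(\nu\cdot v)_\pm\,\mu$.

\begin{lemma}\label{curv}
If $\one_F\in\Sc_\Gamma(B_{4r})$, then
\[
\iint_{B_r\times B_r}|\nu(x)-\nu(y)|^3k\,d\mu(x)\,d\mu(y)\lesssim r^{n-2-s}.
\]
\end{lemma}

\begin{proof}
Use \eqref{S2} with $D=B_{4r}$, $|v|=1$, $\eta=1$ in $B_r$ and $|\nabla\eta|\lesssim1/r$. By \eqref{S1} and \eqref{diag}, the right-hand side is at most $Cr^{n-2-s}$. Now integrate in $v$. If the unit vectors $a$ and $b$ form the angle $\theta$, then
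\[
\int_{S^{n-1}}(a\cdot v)_-(b\cdot v)_+\,dv=c_n(\sin\theta-\theta\cos\theta)\ge c|a-b|^3.\qedhere
\]
\end{proof}

\begin{lemma}\label{nonflat}
For every $\epsilon>0$ there is $c_\epsilon>0$ such that, if $\one_F\in\Sc_\Gamma(B_r)$ and $\ex(F;0,r)\ge\epsilon$, then
\[
\iint_{B_r\times B_r}|\nu(x)-\nu(y)|^3\,d\mu(x)\,d\mu(y)\ge c_\epsilon r^{2n-2}.
\]
\end{lemma}

\begin{proof}
Take $r=1$, and suppose that the integral tends to zero along a sequence $F_j$. By \eqref{S1}, we may assume that $F_j\to F$ in $L^1(B_1)$. Along a subsequence, either $\mu_j(B_1)\to0$, or $\int_{B_1}|\nu_j-e|\,d\mu_j\to0$ for some unit vector $e$. In both cases $D\one_F$ is a non-negative measure times a constant vector. Hence $F$ agrees with a half-space in $B_1$, which contradicts $\ex(F_j;0,1)\ge\epsilon$.
\end{proof}

\section{Monotonicity and regularity of flat sets}\label{sec4}

The next lemma is where we use the different homogeneities of the two sides of \eqref{S2}.

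\begin{lemma}\label{mono}
For every $c_1>0$ there is $\epsilon_0>0$ such that the following holds. Let $\one_F\in\Sc_\Gamma(B_R)$ with $R\ge4$, let $v\in\R^n$ and let $\theta>0$. Assume that
\begin{enumerate}[\rm(i)]
\item $(\nu\cdot v)_-\le\theta$ holds $\mu$-a.e.\ in $B_2$,
\item $\psi_+(B_1)\ge c_1\theta$,
\item $\displaystyle\psi_-(B_2)+\int_{B_R\setminus B_2}|y|^{-n-s}\,d\psi_-(y)+|v|R^{-1-s}\le\epsilon_0\theta$.
\end{enumerate}
Then $\psi_-(B_1)=0$.
\end{lemma}

\begin{proof}
Set $t_i:=1+2^{-i}$, $m_i:=\psi_-(B_{t_i})$ and $\gamma:=(1-s)/(n-1)$. Fix $A\ge2^{n+2}$ with $A^\gamma\ge4$. We show by induction that
\begin{equation}\label{ind}
m_i\le\epsilon_0\theta A^{-i},
\end{equation}
which implies the result. The case $i=0$ is contained in (iii). Suppose that \eqref{ind} holds up to $i$. We apply \eqref{S2} in $D=B_R$, with $0\le\eta\le1$ equal to $1$ in $B_{t_{i+1}}$, vanishing outside the ball of radius $(t_i+t_{i+1})/2$, and such that $|\nabla\eta|\lesssim2^i$. Put $I:=\int\eta^2\,d\psi_-$, so that $I\ge m_{i+1}$.

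By (ii), the left-hand side of \eqref{S2} is at least $3^{-n-s}c_1\theta I$. By (iii), the last term is at most $\Gamma\epsilon_0\theta I$.

In the remaining term, consider first the pairs with one point outside $B_{t_i}$. For $j<i$, the set $B_{t_j}\setminus B_{t_{j+1}}$ has distance at least $c2^{-j}$ from the support of $\eta$. By \eqref{ind} and (iii), these pairs contribute at most
\[
CI\Big(\sum_{j<i}2^{j(n+s)}m_j+\epsilon_0\theta\Big)\le C\epsilon_0\theta I.
\]
Next, let $x\in B_{t_i}$ and $\rho:=(m_i/\theta)^{1/(n-1)}\le1$. We may assume that $m_i>0$. From (i) and \eqref{diag},
\[
\int_{B_{t_i}}|x-y|^{2-n-s}\,d\psi_-(y)\lesssim\theta\rho^{1-s}+m_i\rho^{2-n-s}=2\theta(m_i/\theta)^\gamma.
\]
So the pairs in $B_{t_i}\times B_{t_i}$ contribute at most $C4^i\theta(m_i/\theta)^\gamma m_i\le C\epsilon_0^\gamma\theta m_i$.

If $\epsilon_0$ is small, the multiples of $I$ are absorbed by the left-hand side. We are left with $c_1m_{i+1}\le C\epsilon_0^\gamma m_i$, and so $m_{i+1}\le m_i/A$.
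\end{proof}

\begin{prop}\label{regS}
There are $\epsilon_1,\alpha_0>0$ such that the following holds. If $\one_F\in\Sc_\Gamma(B_1)$ and $|(F\triangle\{x_n>0\})\cap B_1|\le\epsilon_1$, then
\[
\ex(F;0,\vartheta)\lesssim\vartheta^{\alpha_0}\qquad\text{for all }\vartheta\in(0,1).
\]
\end{prop}

\begin{proof}
We first show that $F$ is Lipschitz near the origin. Dilate $B_1$ to $B_{2R}$, with $R$ large and fixed, and consider the vectors $v=e_n\pm e_i$, for $i<n$. By Lemma~\ref{closed}, as $\epsilon_1\to0$ we have $\psi_-(B_R)\to0$ and $\liminf\psi_+(B_1)\ge c_n>0$, uniformly in $F$. Hence Lemma~\ref{mono} applies with $\theta=2$, if $R$ is large and then $\epsilon_1$ is small. We obtain
\begin{equation}\label{cone}
|\nu_i|\le\nu_n\qquad\mu\text{-a.e., for all }i<n,
\end{equation}
in a ball of fixed radius. There $\one_F$ is monotone in an open cone of directions. So, in a smaller ball, $F$ is trivial or is the epigraph of a Lipschitz function, with slope bounded in terms of $n$.

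Dilate again, so that this smaller ball becomes $B_{2R}$, for a new large $R$. Fix $x_0\in\partial F\cap B_1$ and $i<n$, and let $q:=\nu_i/\nu_n\in[-1,1]$. We construct nested intervals $[a_m,b_m]$, $m\in\mathbb Z$, of length $2\cdot4^{-\alpha_0m}$, such that
\[
a_m\le q\le b_m\qquad\mu\text{-a.e.\ in }B_{4^{-m}}(x_0)\cap B_R(x_0).
\]
For $m\le0$ we take intervals centered at zero. Suppose that they have been constructed up to some $m\ge0$. Rescale $B_{4^{-m-1}}(x_0)$ to $B_1$, so that $B_R(x_0)$ becomes $B_{R'}$ with $R'=4^{m+1}R$. Set $\theta:=b_m-a_m$ and $h:=1-4^{-\alpha_0}$, and assume that $h\le1/4$.

Suppose that $q\ge(a_m+b_m)/2$ on at least half of the $\mu$-measure of $B_1$, and take $v:=e_i-(a_m+h\theta)e_n$. Then
\[
\nu\cdot v=\nu_n\,(q-a_m-h\theta).
\]
Since $\partial F$ is a Lipschitz graph through the origin and $\nu_n\ge n^{-1/2}$, condition (ii) of Lemma~\ref{mono} holds with $c_1$ depending only on $n$. For $j\ge0$, in $B_{4^{j+1}}\cap B_{R'}$ we have
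\[
(\nu\cdot v)_-\le a_m-a_{m-j}+h\theta\le(4^{\alpha_0j}-1+h)\,\theta.
\]
This gives (i). It also bounds the left-hand side of (iii) by
\[
C\theta\Big(\sum_{j\ge0}(4^{\alpha_0j}-1+h)\,4^{-j(1+s)}+R^{-1-s}\Big),
\]
which is at most $\epsilon_0\theta$ when $\alpha_0$ is small and $R$ is large. Lemma~\ref{mono} yields $q\ge a_m+h\theta$ in $B_1$, and we set $[a_{m+1},b_{m+1}]:=[a_m+h\theta,b_m]$. In the opposite case we argue in the same way with $v:=(b_m-h\theta)e_n-e_i$.

Thus $\partial F$ is a $C^{1,\alpha_0}$ graph, with bounded norm, in a ball of fixed radius. The estimate follows.
\end{proof}

\section{Construction of comparison sets}\label{sec5}

\subsection{A kernel of shrinking range}
In $B:=B_1$ we use the weight $\varrho(x):=(1-|x|^2)/2$, which is $1$-Lipschitz and comparable to the distance from $\partial B$. Fix a smooth $\phi:[0,+\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,+\infty)$. Define
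\[
\zeta(x,y):=\phi\Big(\frac{10^4|x-y|^2}{\varrho(x)\varrho(y)}\Big)\quad\text{for }x,y\in B,
\]
and $\zeta:=0$ otherwise. For $x\in B$ we have
\begin{equation}\label{zeta}
\zeta=1\ \text{ if }|x-y|\le\frac{\varrho(x)}{200},\qquad\zeta=0\ \text{ if }|x-y|\ge\frac{\varrho(x)}{50},\qquad|\nabla\zeta|\lesssim\frac1{\varrho(x)}.
\end{equation}
We set $N(x,y):=K(x-y)\zeta(x,y)$ and
\[
P_N(F):=\frac12\iint_{B\times B}|\one_F(x)-\one_F(y)|\,N(x,y)\,dx\,dy.
\]
The point of this truncation is that no point of $B$ interacts with a neighborhood of $\partial B$.

\begin{prop}\label{exist}
There is a universal $\Gamma$ with the following property. Let $\kappa\ge1$, and let $G$ be locally Lipschitz in $B$, with
\begin{equation}\label{G}
|G|+\varrho|\nabla G|\lesssim\kappa^{1+s}\varrho^{-s}.
\end{equation}
Then $F\mapsto P_N(F)+\int_FG$ has a minimizer among the subsets of $B$ such that
\[
|D\one_F|(B_{1/4})\lesssim\kappa\qquad\text{and}\qquad\one_F\in\Sc_\Gamma(B_\sigma),\quad\text{where }\sigma:=10^{-4}/\kappa.
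\]
\end{prop}

The rest of this section proves Proposition~\ref{exist}.

\subsection{An Allen--Cahn approximation}
Write $K(z)=a(z)|z|^{-n-s}$. Choose smooth even functions $a_j$ with values in $[\lambda,\Lambda]$, each constant near the origin, such that $a_j\to a$ a.e. Let $K_j$ and $N_j$ be the corresponding kernels. Choose also smooth functions $G_j\to G$, locally uniformly in $B$, which satisfy \eqref{G} uniformly in $j$.

Let $W(u):=u^2(1-u)^2$. Let $\Phi(u):=3u^2-2u^3$ on $[0,1]$, extended by constants to $\R$. Since $\varrho^{-s}$ is integrable, the functional
\[
\mathcal J_j(u):=\frac12\iint_{B\times B}(u(x)-u(y))^2N_j\,dx\,dy+\int_B\big(jW(u)+G_j\Phi(u)\big)\,dx
\]
has a minimizer $u=u_j$, by the direct method. By truncation, $u$ takes values in $[0,1]$. It is a weak solution of
\begin{equation}\label{EL}
2\int(u(x)-u(y))N_j(x,y)\,dy+jW'(u)+G_j\Phi'(u)=0\qquad\text{in }B.
\end{equation}
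The kernel $N_j$ differs from a multiple of $k$ by a kernel that is smooth for $x\in B$ and vanishes near the diagonal. The interior estimates for the fractional Laplacian, see e.g.~\cite{Sil07}, can therefore be bootstrapped at the scale $\varrho(x)$. They show that $u$ is smooth in $B$ and that
\begin{equation}\label{apriori}
\sup_B\varrho\,|\nabla u|<+\infty,
\end{equation}
with a bound that depends on $j$.

If $u$ attains the value $0$ or $1$, then \eqref{EL} forces it to be constant, and the estimates below are trivial. Otherwise $0<u<1$, and the second variation
\[
\mathcal B(\varphi_1,\varphi_2):=\iint(\varphi_1(x)-\varphi_1(y))(\varphi_2(x)-\varphi_2(y))N_j\,dx\,dy+\int\big(jW''(u)+G_j\Phi''(u)\big)\varphi_1\varphi_2\,dx
\]
is non-negative on Lipschitz functions with compact support in $B$.

\begin{lemma}\label{cacc}
Let $\psi:=v\cdot\nabla u$, and let $\eta$ be Lipschitz with compact support in $B$. Then
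\begin{equation}\label{A}
\begin{split}
2\iint\eta(x)^2\psi_-(x)\psi_+(y)N_j\,dx\,dy\le{}&\iint(\eta(x)-\eta(y))^2\psi_-(x)\psi_-(y)N_j\,dx\,dy\\
&+C|v|\,\kappa^{1+s}\int\varrho^{-1-s}\eta^2\psi_-\,dx.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Put $y=x+z$ in \eqref{EL} and differentiate in $x$. No derivative falls on $K_j(z)$. The derivative of $\zeta(x,x+z)$ is supported where $|z|$ is comparable to $\varrho(x)$. Hence, by \eqref{zeta} and \eqref{G},
\[
\mathcal B(\psi,\varphi)=\int g\,\varphi\,dx,\qquad\text{with }|g|\lesssim|v|\,\kappa^{1+s}\varrho^{-1-s},
\]
for all Lipschitz $\varphi$ with compact support. Take $\varphi:=\eta^2\psi_-$. Since $\psi_+\psi_-=0$,
\[
\mathcal B(\psi_+,\varphi)=-2\iint\eta(x)^2\psi_-(x)\psi_+(y)N_j\,dx\,dy.
\]
The identity $(a-b)(a\xi^2-b\eta^2)=(a\xi-b\eta)^2-ab(\xi-\eta)^2$ gives
\[
\mathcal B(\psi_-,\varphi)=\mathcal B(\eta\psi_-,\eta\psi_-)-\iint(\eta(x)-\eta(y))^2\psi_-(x)\psi_-(y)N_j\,dx\,dy.
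\]
We subtract these two equations and use $\mathcal B(\eta\psi_-,\eta\psi_-)\ge0$.
\end{proof}

\subsection{A uniform bound on the total variation}
The next estimate does not involve derivatives of the kernel. It is essential that it is sublinear in the size $\kappa^{1+s}$ of the force.

\begin{lemma}\label{bv}
For all $x\in B$ and $r\le\varrho(x)/50$,
\begin{equation}\label{BV}
\int_{B_r(x)}|\nabla u|\lesssim r^{n-1}\Big(1+\frac{\kappa r}{\varrho(x)}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Theta$ be the best constant in \eqref{BV} over all $x$ and all $r\le\varrho(x)/1000$. It is finite by \eqref{apriori}. By covering, \eqref{BV} holds with constant $C\Theta$ in the whole range $r\le\varrho(x)/50$. So it suffices to bound $\Theta$.

Fix $x$ and $r\le\varrho(x)/1000$, and set $w:=1+\kappa r/\varrho(x)$. We use \eqref{A} with $|v|=1$ and with $\eta$ equal to $1$ in $B_{2r}(x)$, supported in $B_{3r}(x)$ and such that $|\nabla\eta|\lesssim1/r$. For $x'\in B_{3r}(x)$, a dyadic decomposition gives
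\[
\int\min\Big\{1,\frac{|x'-y|^2}{r^2}\Big\}|\nabla u(y)|\,N_j(x',y)\,dy\lesssim\frac{\Theta w}{r^{1+s}}\Big(\sum_{i\le0}2^{i(1-s)}+\sum_{i>0}2^{-is}\Big).
\]
Moreover $\kappa^{1+s}\varrho(x)^{-1-s}\le w^{1+s}r^{-1-s}$. Hence the right-hand side of \eqref{A} is at most $Cr^{n-2-s}(\Theta^2w^2+\Theta w^{2+s})$.

For small $\ell$, cover $B_r(x)$ by at most $C\ell^{-n}$ disjoint cubes $Q\subset B_{2r}(x)$ of side $\ell r$. On $Q\times Q$ we have $N_j\ge c(\ell r)^{-n-s}$, by \eqref{zeta}. Therefore
\[
\sum_Q\int_Q\psi_+\int_Q\psi_-\lesssim\ell^{n+s}r^{2n-2}\big(\Theta^2w^2+\Theta w^{2+s}\big).
\]
On the other hand,
\[
\Big(\int_Q|\psi|\Big)^2=4\int_Q\psi_+\int_Q\psi_-+\Big(\int_Q\psi\Big)^2,
\]
and $|\int_Q\psi|\lesssim(\ell r)^{n-1}$ by the divergence theorem. We apply the Cauchy--Schwarz inequality and sum over $v=e_1,\dots,e_n$, to find
\[
\Big(r^{1-n}\int_{B_r(x)}|\nabla u|\Big)^2\lesssim\ell^s\big(\Theta^2w^2+\Theta w^{2+s}\big)+\ell^{-2}.
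\]
With $\ell:=\epsilon/w$, the right-hand side is at most $w^2(\epsilon^s\Theta^2+\Theta+\epsilon^{-2})$. Taking the supremum over $x$ and $r$, we get $\Theta^2\le C(\epsilon^s\Theta^2+\Theta+\epsilon^{-2})$. A small universal $\epsilon$ gives $\Theta\le C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exist}]
We claim that $u_j\in\Sc_\Gamma(B_\sigma)$ for a universal $\Gamma$. Let $D=B_r(x_0)\subset B_\sigma$, so that $\kappa r\le1$. Then \eqref{S1} follows from \eqref{BV}. On $D\times D$ we have $\lambda k\le N_j\le\Lambda k$. For $x\in B_{r/2}(x_0)$, \eqref{BV} gives
\[
\int_{B\setminus D}|\nabla u_j(y)|\,N_j(x,y)\,dy\lesssim r^{-1-s}+\kappa r^{-s}\lesssim r^{-1-s}.
\]
Since also $\kappa^{1+s}\le r^{-1-s}$, inequality \eqref{S2} follows from \eqref{A}.

By \eqref{BV}, a subsequence of $u_j$ converges a.e.\ in $B$. As $\mathcal J_j(u_j)\le\mathcal J_j(0)=0$, we have $\int_BW(u_j)\to0$, so the limit is the indicator of a set $F$. If $P_N(F')<+\infty$, then Fatou's Lemma and dominated convergence give
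\[
P_N(F)+\int_FG\le\liminf_j\mathcal J_j(u_j)\le\lim_j\mathcal J_j(\one_{F'})=P_N(F')+\int_{F'}G.
\]
Thus $F$ is a minimizer. The two remaining properties follow from \eqref{BV} and Lemma~\ref{closed}.
\end{proof}

From now on, $\Gamma$ is the constant of Proposition~\ref{exist}.

\section{Approximation of minimizers}\label{sec6}

For $t\in(0,1)$ and a ball $U$, we measure the size of $\partial E$ at the relative scale $t$ by
\[
X(t,U):=1+\sup_{B_\rho(y)\subset U}\frac{|T_{t\rho}\cap B_\rho(y)|}{t\rho^n}.
\]
Trivially $X(t,U)\lesssim1/t$, while $X$ is bounded for a smooth hypersurface.

\begin{lemma}\label{step}
There is a universal $t_0>0$ such that the following holds. Let $t<t_0$ and $R:=t^{-1/s}$. Let $E$ be a $t$-minimizer in $B_{2R}$, and put $X:=X(t,B_{2R})$. Let $M\ge1$ and $\kappa:=(MX)^{1/(1+s)}$. Then there is a set $F$ such that
\[
|(E\triangle F)\cap B_1|\lesssim M^{-s}tX,\qquad|D\one_F|(B_{1/4})\lesssim\kappa,\qquad\one_F\in\Sc_\Gamma(B_{10^{-4}/\kappa}).
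\]
\end{lemma}

\begin{proof}
\emph{Step 1: freezing the distant interactions.} For $x\in B$, let
\[
f(x):=\int_{\R^n}\big(1-2\one_E(x+z)\big)\big(1-\zeta(x,x+z)\big)K(z)\,dz,
\]
so that $|f|\lesssim\varrho^{-s}$. We claim that, for every $F$ that agrees with $E$ outside $B$,
\begin{equation}\label{frozen}
P_N(E)+\int_{E\cap B}f\le P_N(F)+\int_{F\cap B}f+t\,|E\triangle F|.
\end{equation}
If $F\supset E$ or $F\subset E$, and $A:=E\triangle F$, then the energy associated with the kernel $K-N$ changes, from $E$ to $F$, by
\[
\int_B(\one_F-\one_E)f-\iint_{A\times A}(K-N)\le\int_B(\one_F-\one_E)f.
\]
So in these cases \eqref{frozen} follows from the minimality of $E$. In general, we add the inequalities for $E\cup F$ and $E\cap F$, and use $P_N(E\cup F)+P_N(E\cap F)\le P_N(E)+P_N(F)$.

\emph{Step 2: smoothing the force.} Let $|h|\le t\varrho(x)$. For $\varrho(x)\le\rho\le R$,
\[
\int_{B_\rho(x)}|\one_E(y+h)-\one_E(y)|\,dy\le|T_{t\rho}\cap B_\rho(x)|\le tX\rho^n.
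\]
We split the integral defining $f$ into dyadic annuli and use \eqref{zeta}. This gives
\[
|f(x+h)-f(x)|\lesssim tX\varrho(x)^{-s}+R^{-s}\lesssim tX\varrho(x)^{-s}.
\]
A partition of unity at the scale $t\varrho$ now provides a smooth function $g$ with
\begin{equation}\label{g}
|g|\lesssim\varrho^{-s},\qquad|f-g|\lesssim tX\varrho^{-s},\qquad|\nabla g|\lesssim X\varrho^{-1-s}.
\end{equation}

\emph{Step 3: penalization.} Let $d(x)$ be equal to $\min\{\dist(x,\partial E),\varrho(x)\}$ outside $E$, and to its opposite in $E$. The function
\[
G:=g+MX\varrho^{-1-s}d
\]
satisfies \eqref{G}. Let $F$ be given by Proposition~\ref{exist}, extended by $E$ outside $B$, and put $A:=E\triangle F$. It only remains to estimate $|A|$.

We compare $F$ with $E\cap B$ in the functional of Proposition~\ref{exist}, and add \eqref{frozen}. By \eqref{g}, we obtain
\[
\int_A\varrho^{-1-s}|d|\le\frac{C_1t}M\int_A\varrho^{-s}
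\]
for a universal $C_1$. Let $A_0:=A\cap\{|d|\le2C_1t\varrho/M\}$. The last inequality implies that
\[
\int_A\varrho^{-s}\le2\int_{A_0}\varrho^{-s}.
\]
Cover $B$, with bounded overlap, by balls $B_{\rho_i}(x_i)$ with $\rho_i=\varrho(x_i)/10$. If $t_0$ is small, the part of $A_0$ in such a ball lies in $T_{Ct\rho_i/M}$. By \eqref{c1} and the definition of $X$,
\[
|A_0\cap B_{\rho_i}(x_i)|\lesssim M^{-s}\,|T_{Ct\rho_i}\cap B_{C\rho_i}(x_i)|\lesssim M^{-s}tX\rho_i^n.
\]
Since $\sum_i\rho_i^{n-s}\lesssim\int_B\varrho^{-s}\lesssim1$, we conclude that $|A|\lesssim M^{-s}tX$.
\end{proof}

\begin{prop}\label{approx}
There are universal $\beta,r_0>0$ such that the following holds. If $E$ is a $1$-minimizer in $B_2$, $x\in B_1$ and $\rho\le r_0$, then there is a set $F$ with
\[
\one_F\in\Sc_\Gamma(B_\rho(x))\qquad\text{and}\qquad|(E\triangle F)\cap B_\rho(x)|\le\rho^{n+\beta}.
\]
\end{prop}

\begin{proof}
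Let $t<t_0$, and suppose that $r':=17\,r\,t^{-1/s}\le1$. We first show that
\begin{equation}\label{boot}
X(t,B_r(x))\lesssim X(t,B_{r'}(x))^{1-s^2/4}.
\end{equation}
Given $B_\rho(y)\subset B_r(x)$, rescale $B_{8\rho}(y)$ to $B_1$. Then $E$ becomes a $t$-minimizer in $B_{2R}$, with $R=t^{-1/s}$, and this ball corresponds to a subset of $B_{r'}(x)$. Apply Lemma~\ref{step} with $M:=X^{s/2}$. By \eqref{c2},
\[
\frac{|T_{t/8}\cap B_{1/8}|}t\lesssim(MX)^{\frac1{1+s}}+M^{-s}X=X^{1-\frac s{2+2s}}+X^{1-\frac{s^2}2}\lesssim X^{1-\frac{s^2}4}.
\]
This proves \eqref{boot}.

Set $\gamma:=1/(4n+4)$. We start from $X(t,B_1(x))\lesssim1/t$ and apply \eqref{boot} a universal number of times. We find a universal $m>1/s$ such that, for all small $t$,
\[
X\big(t,B_{2t^{m-1/s}}(x)\big)\le t^{-\gamma}.
\]
Now rescale $B_{t^m}(x)$ to $B_1$ and apply Lemma~\ref{step} with $M=1$. Here $\kappa\le t^{-\gamma/(1+s)}$, so $10^{-4}/\kappa\ge t^\gamma$ for small $t$. In the original variables, with $\rho:=t^{m+\gamma}$, we obtain $\one_F\in\Sc_\Gamma(B_\rho(x))$ and
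\[
|(E\triangle F)\cap B_\rho(x)|\lesssim t^{1-\gamma}t^{mn}=t^{3/4}\rho^n.
\]
Every small $\rho$ is of this form, so the result holds with $\beta:=1/(2m+2\gamma)$.
\end{proof}

\section{Proofs of Theorems~\ref{main} and~\ref{epsreg}}\label{sec7}

By scaling and covering, we may assume that $E$ is a $1$-minimizer in $B_2$ and work in $B_1$.

\begin{lemma}\label{decay}
There are universal $\epsilon_2,r_1,\alpha_1>0$ such that the following holds. If $x\in\partial E\cap B_1$, $r\le r_1$ and $\ex(E;x,r)\le\epsilon_2$, then
\[
\ex(E;x,\rho)\le C_r\,\rho^{\alpha_1}\qquad\text{for all }\rho\le r,
\]
where $C_r$ depends only on universal constants and on a lower bound for $r$.
\end{lemma}

\begin{proof}
Let $F$ be given by Proposition~\ref{approx} in $B_r(x)$. By \eqref{d3}, there is a half-space $H$ with $x\in\partial H$ and
\[
|(F\triangle H)\cap B_r(x)|\le\big(C\epsilon_2^{1/n}+r^\beta\big)r^n.
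\]
If $\epsilon_2$ and $r_1$ are small, Proposition~\ref{regS} applies to $F$. Hence
\begin{equation}\label{camp}
\ex(E;x,\vartheta r)\le C\vartheta^{\alpha_0}+\vartheta^{-n}r^\beta\qquad\text{for all }\vartheta\in(0,1).
\end{equation}
Fix $\vartheta_0$ with $C\vartheta_0^{\alpha_0}\le\epsilon_2/2$, and reduce $r_1$ so that $\vartheta_0^{-n}r_1^\beta\le\epsilon_2/2$. By induction, $\ex(E;x,\vartheta_0^ir)\le\epsilon_2$ for all $i\ge0$. So \eqref{camp} holds with any $\vartheta_0^ir$ in place of $r$.

Let $a:=\beta/(2n+2\beta)$. Given a small $\rho$, choose $i$ such that $\vartheta_0^ir$ is comparable to $\rho^{1-a}$, and use \eqref{camp} with $\vartheta$ comparable to $\rho^a$. We get $\ex(E;x,\rho)\lesssim\rho^{a\alpha_0}+\rho^{\beta/2}$.
\end{proof}

Set $\epsilon_3:=2^{-n}\epsilon_2$. Suppose that $x_0\in\partial E\cap B_{3/4}$ and that
\begin{equation}\label{crit}
\ex(E;x_0,r)\le\epsilon_3\qquad\text{for some }r\le r_1,
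\end{equation}
where we may assume $r_1\le1/4$. Then Lemma~\ref{decay} applies, with radius $r/2$, at every $x\in\partial E\cap B_{r/2}(x_0)$.

By \eqref{d3}, the boundaries of the approximating half-spaces pass close to $x$. So their inner normals at consecutive dyadic scales $\rho$ differ by at most $C_r\rho^{\alpha_1}$, and converge to a unit vector $\nu(x)$. Comparing the half-spaces at two such points $x$ and $y$ at the scale $4|x-y|$, and using \eqref{d3} again, we get
\[
|\nu(x)-\nu(y)|\le C_r|x-y|^{\alpha_1}\qquad\text{and}\qquad|(y-x)\cdot\nu(x)|\le C_r|x-y|^{1+\alpha_1/n}.
\]
Thus, near $x_0$, the set $\partial E$ lies in a Lipschitz graph over $\nu(x_0)^\perp$. It is the whole graph, because it separates $E$ from its complement. The two estimates show that this graph is $C^{1,\alpha}$, with $\alpha:=\alpha_1/n$. The size of the neighborhood depends only on $r$ and on universal constants.

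\subsection*{Proof of Theorem~\ref{epsreg}}
Rescale $B_r(x_0)$ to $B_2$. If $\epsilon_*\le(r_1/2)^n\epsilon_3$, then \eqref{crit} holds at the origin with $r=r_1$, and the above argument applies. \qed

\subsection*{Proof of Theorem~\ref{main}}
Let $\Sigma$ be the set of points of $\partial E$ near which $\partial E$ is not a $C^{1,\alpha}$ hypersurface. It is relatively closed. By what we have just proved,
\begin{equation}\label{sing}
\ex(E;x,r)>\epsilon_3\qquad\text{for all }x\in\Sigma\cap B_{3/4}\text{ and all }r\le r_1.
\end{equation}
Put $p:=n-2-s$, and let $j_0$ be a large integer, to be chosen universal. Let $x_0\in\Sigma\cap B_{2/3}$ and $r\le r_2$, where $r_2$ is small in dependence on $j_0$. For $2\le j\le j_0$, take a maximal family of disjoint balls of radius $2^{-j}r$ centered in $\Sigma\cap B_r(x_0)$, and let $\mathcal N_j$ be its cardinality.

Let $F$ be given by Proposition~\ref{approx} in $B_{8r}(x_0)$. If $r_2$ is small, \eqref{sing} shows that $F$ has flatness at least $\epsilon_3/2$ in each of these balls. By Lemma~\ref{nonflat},
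\[
\mathcal N_j\,(2^{-j}r)^{2n-2}\lesssim\iint_{\substack{x,y\in B_{2r}(x_0)\\|x-y|\le2^{1-j}r}}|\nu(x)-\nu(y)|^3\,d\mu(x)\,d\mu(y),
\]
where $\nu$ and $\mu$ refer to $F$. We multiply by $(2^{-j}r)^{-n-s}$ and sum over $j$. Since
\[
\sum_j(2^{-j}r)^{-n-s}\,\one_{\{|x-y|\le2^{1-j}r\}}\lesssim k(x,y),
\]
Lemma~\ref{curv} gives
\begin{equation}\label{count}
\sum_{j=2}^{j_0}\mathcal N_j\,2^{-jp}\le C_2,
\end{equation}
where $C_2$ is universal and does not depend on $j_0$.

If $n=2$, then $p=-s$ and $\mathcal N_{j_0}\ge1$. So \eqref{count} is impossible for large $j_0$, and $\Sigma$ is empty.

Let now $n\ge3$. Choose $j_0$ with $2^pC_2/(j_0-1)\le1/2$, and then $\delta\in(0,p)$ with $2^{j_0\delta}\le2$. By \eqref{count}, some $j\in\{2,\dots,j_0\}$ satisfies $\mathcal N_j\,2^{(1-j)p}\le1/2$. Doubling the radii of the corresponding family, we cover $\Sigma\cap B_r(x_0)$ by balls centered in this set, whose radii $r_i$ satisfy
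\[
2^{-j_0}r\le r_i\le\frac r2\qquad\text{and}\qquad\sum_ir_i^{\,p-\delta}\le r^{\,p-\delta}.
\]
Start from a ball of radius $r_2$ centered in $\Sigma\cap B_{1/2}$, and repeat this construction in each new ball until its radius drops below a given $\rho$. All centers stay in $B_{2/3}$, and the final radii lie in $[2^{-j_0}\rho,\rho)$. Hence the final cover has at most $C\rho^{-(p-\delta)}$ elements. This is the required bound on the Minkowski dimension. \qed

\subsection*{Proof of Corollary~\ref{bern}}
Rescale $B_R(x_0)$ to $B_2$, along a sequence $R\to+\infty$. We claim that \eqref{crit} holds at the origin for some $r$ bounded below by a universal constant. Under the assumption on $\ex(E;x_0,R)$, this holds with $r=r_1$, as in the proof of Theorem~\ref{epsreg}. If $n=2$, the derivation of \eqref{count} shows that the flatness cannot exceed $\epsilon_3$ at the universal scale $2^{-j_0}r_2$.

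Lemma~\ref{decay} now gives, in the original variables, $\ex(E;x_0,\rho)\lesssim(\rho/R)^{\alpha_1}$ for every fixed $\rho$. Letting $R\to+\infty$, we see that $E$ agrees with a half-space in every ball centered at $x_0$. \qed

\appendix

\section{Examples of kernels}\label{app}

\begin{example}{\rm
For any norm $\|\cdot\|$ on $\R^n$, the kernel $\|z\|^{-n-s}$ satisfies \eqref{K1} and \eqref{K2}. So our results cover the anisotropic fractional perimeters of~\cite{Lud}, with no smoothness or strict convexity of the unit ball. In particular, crystalline norms are allowed.}
\end{example}

\begin{example}{\rm
For any measurable set $Z=-Z$, the kernel $(1+\one_Z(z))\,|z|^{-n-s}$ satisfies \eqref{K1} and \eqref{K2}. Its rescalings need not converge, and it need not have a trace on any hyperplane.}
\end{example}

\begin{example}{\rm
Suppose that $K\ge0$ is even, satisfies \eqref{K2} only in some ball $B_{\bar r}$, and is integrable outside it. Let $\widetilde K$ be equal to $K$ in $B_{\bar r}$ and to $\lambda|z|^{-n-s}$ elsewhere. Then $K-\widetilde K$ is integrable, so a minimizer for $K$ is an $\omega$-minimizer for $\widetilde K$, with $\omega=\|K-\widetilde K\|_{L^1(\R^n)}$. Hence Theorem~\ref{main} also applies to such kernels, including compactly supported ones.}
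\end{example}

\end{document}
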